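\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\e}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\newcommand{\qed}{\hfill$\square$\par\medskip}

\begin{document}

\title{\textbf{Reconstruction of a log-correlated field\\ from its imaginary chaos in dimension one}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a log-correlated Gaussian field in dimension $d$, and let $\mu=\wick{e^{i\beta\Gamma}}$ be its imaginary multiplicative chaos, $0<\beta<\sqrt d$. When $d\geq2$, Aru and Junnila proved that $\mu$ determines the gradient of $\Gamma$ for every $\beta$. We treat the remaining dimension $d=1$ and find a phase transition at $\beta=1/\sqrt2$. Below this value, the chaos on any interval determines the field on that interval up to an additive constant. Above it, for a non-degenerate field, it does not. The critical value itself is left open.
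\end{abstract}

\section{Introduction}

This paper asks whether a rough Gaussian signal on the line can be recovered from its complex exponential. Let $\Gamma$ be a centered Gaussian field on an open interval $I$, with covariance
\begin{equation}\label{cov}
\E[\Gamma(x)\Gamma(y)]=-\log|x-y|+g(x,y),
\end{equation}
where $g$ is continuous and belongs to $H^1_{\rm loc}(I\times I)$. For $0<\beta<1$, the \emph{imaginary chaos} of $\Gamma$ is the random distribution
\begin{equation}\label{chaos}
\mu_\Gamma=\wick{e^{i\beta\Gamma}}=\lim_{\eta\to0}\exp\Big(i\beta\,\Gamma*\rho_\eta+\frac{\beta^2}{2}\E[(\Gamma*\rho_\eta)^2]\Big),
\end{equation}
where $\rho_\eta$ is a smooth, compactly supported mollifier of width $\eta$. In dimension $d$ the same construction works for $\beta<\sqrt d$. Imaginary chaos is the interaction term of the sine-Gordon model, and it arises in scaling limits of the XOR-Ising model and of random unitary matrices, see \cite{JSW,LRV1}.

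The reconstruction problem is well understood for real chaos: Berestycki, Sheffield and Sun \cite{BSS} recovered the planar free field from its Liouville measure, and Vihko \cite{Vih} treated general dimensions. The imaginary case is harder, because a phase is only known modulo $2\pi$. For the planar lattice free field observed modulo a period, Garban and Sep\'ulveda \cite{GS} showed that reconstruction succeeds for large periods and fails for small ones. In the continuum, Aru and Junnila \cite{AJ} proved that $\mu_\Gamma$ determines $\nabla\Gamma$ for all $\beta<\sqrt d$, provided $d\geq2$. To the best of our knowledge, the case $d=1$ has remained open for every $\beta$.

A related measurability result is due to Nourdin and Tran \cite[Proposition 1.2]{NT}. They compute a renormalized quadratic functional of a Hermite process at a vanishing scale, and show that it converges on the original probability space. A hidden functional of the Gaussian noise thereby becomes a function of the non-Gaussian observation. The same mechanism gives the exact drift identification of \cite{CKM}, and the estimator of \cite{AJ} is also a small-scale quadratic functional. In dimension one that estimator is too noisy. We use renormalized small-scale polynomials of the chaos to estimate the \emph{phases} of a smoothed field instead. As in \cite{NT}, self-similarity and high moments control the errors. Our estimators have negligible bias, which allows us to simulate from the chaos a very noisy experiment whose accuracy is governed by a sine-Gordon measure.

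We turn to precise statements. All $\sigma$-fields are completed.

\begin{defi}\label{def}
Let $J$ be an open interval with compact closure in $I$. We write $\mathcal F_J$ for the $\sigma$-field generated by $\mu_\Gamma(f)$, $f\in C_c^\infty(J)$. We call $\Gamma$ \emph{non-degenerate on $J$} if $\E[\Gamma(f)^2]\geq c\|f\|^2_{H^{-1/2}}$ for some $c>0$ and all $f\in C_c^\infty(J)$.
\end{defi}

An example is the restriction of a planar Dirichlet free field to a compact segment inside its domain.

The main theorem rests on the following localization property. Here $\T=\R/2\pi\mathbb Z$, and $X_\e$ is the mean-zero log-correlated field on $\T$ smoothed at scale $\e$, defined in Section \ref{sec:circle}.

\begin{prop}\label{SG}
Let $0<b<2$ and $b/2<\alpha<1$. Let $U$ be uniform on $\T$ and independent of $X_\e$. Write $\langle\cdot\rangle_{z,\e}$ for the law of $\phi=U+\sqrt b\,X_\e$ weighted by $\exp(z\int_\T\cos\phi(x)dx)$ and normalized. There are $\e_n\to0$ and $0<z_n\leq\e_n^{-\alpha}$ such that the law of $\phi-U$ under $\langle\cdot\rangle_{z_n,\e_n}$ converges weakly on $H^{-1}(\T)$ to a measure with an atom at $0$.
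\end{prop}

\begin{theorem}\label{main}
Let $\Gamma$ satisfy (\ref{cov}), and let $J$ be as in Definition \ref{def}.
\begin{enumerate}
\item {\rm [Reconstruction]} If $0<\beta<1/\sqrt2$, then $\Gamma(f')$ is $\mathcal F_J$-measurable for every $f\in C_c^\infty(J)$.
\item {\rm [Non-reconstruction]} If $1/\sqrt2<\beta<1$ and $\Gamma$ is non-degenerate on $J$, then $\Gamma(f')$ is not $\mathcal F_J$-measurable for any nonzero $f\in C_c^\infty(J)$.
\end{enumerate}
\end{theorem}

Thus the theorem of Aru and Junnila extends to the line for $\beta<1/\sqrt2$ and fails for $\beta>1/\sqrt2$. We do not decide the case $\beta=1/\sqrt2$. The threshold enters the two parts in different ways. Part 1 uses Proposition \ref{SG} with $b=4\beta^2$. Part 2 hides jumps of size $2\pi/\beta$ at $(1/\beta)$-thick points of the conjugate field, which requires $1/\beta<\sqrt2$.

Several tools come from elsewhere. Localization for $b<2$ is the prediction of Schmid \cite{Sch}, and the ultraviolet limit of that model was constructed in \cite{LRV2}. Our proof of Proposition \ref{SG} combines Ginibre's inequalities \cite{Gin,FP} with the uniqueness of Ishibashi states \cite{Ish}, which is used in physics to classify conformal boundary conditions of a free boson \cite{GR}. The passage to sums and differences in Section 4 is the duplication device of \cite{Gin,RSD}. Section 5 uses Shamov's view of real chaos as a randomized shift \cite{Sha}.

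Section 2 collects background and reduces the problem to the circle. Proposition \ref{SG} is proved in Section 3. Sections 4 and 5 prove the two parts of Theorem \ref{main}.

\section{Preliminaries}

\subsection{Imaginary chaos}

The mixed two-point function of any two approximations in (\ref{chaos}) is locally bounded by $C|x-y|^{-\beta^2}$ and converges off the diagonal. Dominated convergence gives the following standard facts; see \cite{JSW} for background.
\begin{itemize}
\item[(C1)] The limit (\ref{chaos}) holds in $L^2(\Omega)$ against bounded, compactly supported functions, and in $L^2(\Omega;H^{-s}_{\rm loc})$ for $\beta^2/2<s<1/2$. The generated $\sigma$-field is unchanged if finitely many points are removed from the domain.
\item[(C2)] Up to a deterministic positive continuous factor, $\mu_\Gamma=\lim\eta^{-\beta^2/2}e^{i\beta\Gamma*\rho_\eta}$. Up to such factors, the construction commutes with smooth changes of variable.
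\item[(C3)] If $\Gamma=\Gamma_1+\Gamma_2$, where the $\Gamma_i$ are independent and are either smooth Gaussian fields or multiples of log-correlated fields, then $\mu_\Gamma(f)=\lim_\eta\mu_{\Gamma_1}(f\,\wick{e^{i\beta\Gamma_2*\rho_\eta}})$. So $\mu_\Gamma$ is a function of $(\mu_{\Gamma_1},\Gamma_2)$.
\end{itemize}
By (C2), measurability with respect to the chaos is preserved under equivalent changes of the law of the field. We also use repeatedly that independent information can be discarded: if $V$ is $\mathcal A\vee\mathcal B$-measurable and $\mathcal B$ is independent of $(V,\mathcal A)$, then $V$ is $\mathcal A$-measurable.

\subsection{The field on the circle}\label{sec:circle}

With independent standard Gaussian variables $N_n,N_n'$, set
\[
X(x)=\sum_{n\geq1}\frac{N_n\cos nx+N_n'\sin nx}{\sqrt n},\qquad
C(x)=\E[X(x)X(0)]=-\log|2\sin(x/2)|.
\]
Modulo constants, the law of $X$ is invariant under the M\"obius maps of the circle. On a given arc, $\mu_X$ is almost surely not identically zero. Indeed, vanishing is a tail event of the coefficients, and $\E\mu_X=1$.

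Fix a real $\kappa\in C_c^\infty(-\frac12,\frac12)$ with $\int\kappa=0$ and $\int\kappa^2=1$. Put $k(x)=\int\kappa(u)\kappa(u+x)du$. For $0<\e\leq1$ and $|x|\leq\pi$, define
\[
K_\e(x)=\int_0^\e k(x/r)\frac{dr}r,\qquad C_\e=C-K_\e.
\]
Both kernels have mean zero and nonnegative Fourier coefficients. Those of $C_\e$ are $\chi(\e|n|)/(2|n|)$, where $\chi(s)=\frac1\pi\int_s^\infty\hat k$ is positive and rapidly decreasing, with $\chi(0)=1$. We may therefore write $X=X_\e+X^\e$, with independent summands of covariances $C_\e$ and $K_\e$. The field $X_\e$ is smooth, and its $m$th derivative has variance $O(\e^{-2m})$ for $m\geq1$. The field $X^\e$ has range of dependence $\e$. Moreover,
\begin{equation}\label{kernels}
C_\e(x)=-\log(|x|\vee\e)+O(1),\qquad \e\partial_\e C_\e(x)=xK_\e'(x)=-k(x/\e).
\end{equation}
For signed measures we write $C_\e(v,v')=\iint C_\e(x-y)v(dx)v'(dy)$.

\subsection{Existing results}

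We rely on four known theorems.
\begin{itemize}
\item[(E1)] \emph{Moments} \cite{JSW}. For a field (\ref{cov}) with smooth $g$, a compact set $L\subset I$ and $p<\infty$, one has $\|\mu_\Gamma(f)\|_{L^p(\Omega)}\leq C\|f\|_\infty$ for all $f$ supported in $L$.
\item[(E2)] \emph{Real chaos} \cite{Kah,Ber,Sha}. Let $X^{[N]}$ be the $N$th partial sum of $X$, and let $|\gamma|<\sqrt2$. The martingale $\int_\T\exp(\gamma X^{[N]}-\frac{\gamma^2}2\sum_{n\leq N}\frac1n)dx$ is uniformly integrable, and its limit is almost surely positive.
\item[(E3)] \emph{Fock modules} \cite[Lectures 2 and 8]{KR}. Let $[a_j,a_l]=j\delta_{j+l,0}$, and consider the Fock module with vacuum $v_0$ on which $a_0=s$. The operators $L_n=\frac12\sum_j\wick{a_ja_{n-j}}$ represent the Virasoro algebra with central charge $1$, and $v_0$ has weight $h=s^2/2$. The Verma module of central charge $1$ and weight $h$ is irreducible unless $4h$ is the square of an integer. It has the same graded dimensions as the Fock module. Hence, when $0<h<\frac14$, the vectors $L_{-n_1}\cdots L_{-n_p}v_0$, $n_i\geq1$, span the Fock module.
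\item[(E4)] \emph{Information and mean square error} \cite{GSV}. If $V\in\R^N$ is square integrable and $Y_r=rV+B_r$, with $B$ an independent Brownian motion, then the mutual information satisfies $\mathcal I(V;Y_1)=\frac12\int_0^1\E|V-\E[V|Y_r]|^2dr$.
\end{itemize}

\subsection{Reduction to a half-circle}\label{sec:red}

After an affine change of variable, $J=(0,\pi)$. Consider the completion of $C_c^\infty(J)$ in $H^{-1/2}$. On this space, the covariance form of a field (\ref{cov}) is a coercive form plus a Hilbert--Schmidt one, because $H^1$ kernels define Hilbert--Schmidt forms. Non-degeneracy thus means that the form has no nonzero null vector. This is the case for $X$. By the Feldman--H\'ajek theorem, the laws of $\Gamma|_J$ and $X|_J$ are equivalent for every non-degenerate $\Gamma$.

A degenerate $\Gamma$ becomes non-degenerate when we add an independent field with covariance $e^{-(x-y)^2}$. By (C3), reconstruction for the sum implies reconstruction for $\Gamma$. It therefore suffices to prove both parts of Theorem \ref{main} for $\Gamma=X$ and $J=(0,\pi)$.

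\section{Proof of Proposition \ref{SG}}

Write $\phi=U+\sum_{j\neq0}\phi_je^{ijx}$, $V=\int_\T\cos\phi$ and $\mathcal Z=\E[e^{zV}]$. We drop the indices from $\langle\cdot\rangle_{z,\e}$, and denote covariances by $\langle\cdot\,;\cdot\rangle$.

\medskip
\underline{Coulomb gas and Gaussian bounds}. Let $\M$ be the finite measure on configurations $Q=\sum_{j=1}^nq_j\delta_{x_j}$, with $n\geq0$ and $q_j=\pm1$, given by the weights
\[
\mathcal Z^{-1}\frac{(z/2)^n}{n!}\,e^{-\frac b2C_\e(Q,Q)}\,dx_1\cdots dx_n.
\]
Let $\M_m$ be its restriction to total charge $m$. Expanding $e^{zV}$ gives, for every finite signed measure $v$,
\begin{equation}\label{gas}
\M_m\big[e^{-bC_\e(Q,v)}\big]=e^{\frac b2C_\e(v,v)}\big\langle e^{-imU+i\sqrt bX_\e(v)}\big\rangle\leq e^{\frac b2C_\e(v,v)}.
\end{equation}
In particular, $\M_0$ has mass $1$, $\M_{\pm1}$ has mass $\langle\cos U\rangle$, and
\begin{equation}\label{tail}
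\M_m\big(\pm C_\e(Q,v)\geq t\big)\leq\exp\Big(-\frac{bt^2}{2C_\e(v,v)}\Big),\qquad t\geq0.
\end{equation}
A deterministic shift of $\phi$ multiplies each term in the expansion of $\mathcal Z$ by a unimodular factor. The Cameron--Martin formula then gives
\begin{equation}\label{subg}
\big\langle e^{X_\e(v)}\big\rangle\leq e^{\frac12C_\e(v,v)}.
\end{equation}
So the laws of $(U,\phi-U)$ are tight on $\T\times H^{-1}(\T)$, and each $\phi_j$ has Gaussian tails uniformly in $(z,\e)$.

\medskip
\underline{A lower bound for $\langle\cos U\rangle$}. Fix $\gamma\in(0,1)$ such that $\alpha_0:=b/2+b\gamma<\alpha$. We claim that
\begin{equation}\label{lower}
\langle\cos U\rangle\geq c>0\qquad\mbox{whenever }z\geq\e^{-\alpha_0}.
\end{equation}
The proof is a truncated second moment argument in the spirit of \cite{Ber}.

Let $t=\lceil\log(1/\e)\rceil$. For integers $0\leq l<t$, let $v_{x,l}$ be the uniform probability on $[x-e^{-l},x+e^{-l}]$, and let $v_{x,t}=\delta_x$. By (\ref{kernels}), $C_\e(v_{x,l},v_{x,l})\leq l+O(1)$, and $C_\e(\delta_y,v_{x,l})\geq l-O(1)$ if $|x-y|\leq e^{-l}$. Let $H(Q,x)$ be the indicator that $C_\e(Q,v_{x,l})\leq\gamma l+K$ for all $l\leq t$. By (\ref{tail}), we can fix $K$ so that $\M_0[H(Q,x)]\geq\frac12$.

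Inserting a positive charge at $x$ multiplies the weight by
\[
\lambda(Q,x)=\frac z2\exp\Big(-bC_\e(Q,\delta_x)-\frac b2C_\e(0)\Big).
\]
Define $\Sigma(Q)=\sum_{j:\,q_j=1}(H/\lambda)(Q-\delta_{x_j},x_j)$. Then $\M_1[\Sigma]=\int\M_0[H(Q,x)]dx\geq\pi$, and
\[
\M_1[\Sigma^2]=\int\M_0\Big[\frac{H(Q,x)}{\lambda(Q,x)}\Big]dx
+\iint e^{bC_\e(x-y)}\,\M_{-1}\big[H(Q+\delta_y,x)H(Q+\delta_x,y)\big]dxdy.
\]
The first term is at most $Cz^{-1}\e^{-\alpha_0}\leq C$. In the second, the region $|x-y|>1$ contributes $O(1)$. Elsewhere, let $l\leq t$ be maximal with $|x-y|\leq e^{-l}$. The first indicator forces $C_\e(Q,v_{x,l})\leq-(1-\gamma)l+O(1)$. By (\ref{tail}), the integrand is at most
\[
Ce^{bl-b(1-\gamma)^2l/2}\leq C|x-y|^{-\alpha_0},
\]
which is integrable. The Cauchy--Schwarz inequality now bounds the mass of $\M_1$ from below, proving (\ref{lower}).

\medskip
\underline{Monotonicity and choice of $(z_n,\e_n)$}. For signed measures $f,\tilde f$ with integer total mass, Ginibre's inequality states that
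\begin{equation}\label{gin}
\langle\cos\phi(f);\cos\phi(\tilde f)\rangle\geq0.
\end{equation}
We recall why. Two independent unweighted copies of $\phi$ can be written as $P\pm P'$, with $P,P'$ independent and identically distributed. The covariance equals
\[
2\mathcal Z^{-2}\,\E\Big[\Psi(P)\Psi(P')\exp\Big(2z\int\cos P\cos P'\Big)\Big],\qquad\Psi(P)=\sin P(f)\sin P(\tilde f),
\]
and expanding the exponential produces integrals of squares.

Call $F$ \emph{admissible} if $F=\cos\phi(f)$, where $f-\frac1{2\pi}$ is a real, mean-zero trigonometric polynomial with rational coefficients. For such $F$, put $G=(F-\langle F\rangle)e^{zV}$, and let $DG$, $D^2G$ denote its derivatives in $\phi$.

Let $v$ be a real, mean-zero trigonometric polynomial, and write $v=bC_\e*u$ with $u$ of the same type. Gaussian integration by parts gives $\mathcal Z^{-1}\E[D^2G(v,v)]=\langle F;\phi(u)^2\rangle$. This is nonpositive, by (\ref{gin}) with $\tilde f=ru$ and $r\to0$. By approximation, the sign persists for $v=\kappa_y:=\e^{-1/2}\kappa((\cdot-y)/\e)$, that is,
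\[
\mathcal N(y):=-\mathcal Z^{-1}\E[D^2G(\kappa_y,\kappa_y)]\geq0.
\]
Since $\int\kappa_y(x)\kappa_y(x')dy=k((x-x')/\e)$, we obtain from (\ref{kernels})
\begin{equation}\label{derivs}
z\partial_z\langle F\rangle=z\int\langle F;\cos\phi(x)\rangle dx,\qquad
\e\partial_\e\langle F\rangle=\frac b2\int\mathcal N(y)dy,
\end{equation}
and both integrands are nonnegative.

Enumerate the admissible functions as $F_1,F_2,\ldots$, and follow the path
\[
z=e^{\alpha_0n^2+\tau},\qquad\e=e^{-n^2+\tau},\qquad0\leq\tau\leq n.
\]
For large $n$, it satisfies $\e^{-\alpha_0}\leq z\leq\e^{-\alpha}$. The function $\sum_i2^{-i}\langle F_i\rangle$ is increasing along the path and takes values in $[-1,1]$. So there is a point $(z_n,\e_n)$ of the path at which $\sum_i2^{-i}\frac d{d\tau}\langle F_i\rangle\leq2/n$. Along this sequence, both quantities in (\ref{derivs}) tend to zero for every admissible $F$. We pass to a subsequence along which the law of $(U,\phi-U)$ converges to a limit $\Q$.

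\medskip
\underline{Ward identities}. Let $\xi(x)=e^{imx}$, $m\geq1$. Gaussian integration by parts gives
\begin{equation}\label{ibp}
\E[DG(\xi\phi')]=\frac b2\iint(\xi(x)-\xi(y))\,C_\e'(x-y)\,\E[D^2G(dx,dy)].
\end{equation}
We divide both sides by $\mathcal Z$. Since $DV(\xi\phi')=-\int\xi'\cos\phi$, the left side becomes
\[
\langle DF(\xi\phi')\rangle-z\int\xi'(x)\langle F;\cos\phi(x)\rangle dx=\langle DF(\xi\phi')\rangle+o(1).
\]
By (\ref{kernels}), the kernel on the right side equals
\[
(\xi(x)-\xi(y))C'(x-y)+\int\xi'(u)\kappa_u(x)\kappa_u(y)du+O(\e)\1_{\{|x-y|\leq\e\}}.
\]
The second term contributes $-\frac b2\int\xi'\mathcal N=o(1)$. The measure $e^{-zV}|D^2G|$ gives mass $O(\e+z+z^2\e)$ to $\{|x-y|\leq\e\}$. As $z\e\to0$, the third term also contributes $o(1)$. The first term equals
\[
-\frac i2(e^{imx}+e^{imy})-i\sum_{j=1}^{m-1}e^{ijx}e^{i(m-j)y}.
\]
The two initial exponentials contribute nothing, because they involve a derivative in the uniform variable $U$. In the others we integrate by parts twice, using $\E|\phi_j|^2=b\chi(\e|j|)/(2|j|)$. Rotation invariance gives $\langle\phi_{-j}\phi_{j-m}\rangle=0$. With $\partial_j=\partial/\partial\phi_j$ for $j\neq0$ and $\partial_0=\partial/\partial U$, the limit of (\ref{ibp}) is thus
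\begin{equation}\label{ward}
\Q[\mathcal W_mF]=0,\qquad
\mathcal W_m=\sum_{j\neq0}j\phi_j\partial_{j+m}+\frac2b\sum_{j=1}^{m-1}j(m-j)\phi_{-j}\phi_{j-m}.
\end{equation}
The passage to the limit is justified by (\ref{subg}).

By continuity, (\ref{ward}) holds without the rationality restriction on $f$. By the symmetry $\phi\mapsto-\phi$, it holds for $F=e^{i\phi(f)}$. Differentiating in the coefficients of $f$, we obtain it for all $F$ in the space
\[
\mathcal V=e^{iU}\,\mathbb C[\phi_j:j\neq0].
\]

\medskip
\underline{Identification of the limit}. Set $s=\sqrt b/2$ and $a_0=\bar a_0=s$. For $j\geq1$, define operators on $\mathcal V$ by
\[
a_j=-is\partial_j,\quad a_{-j}=i\Big(\frac{j\phi_j}s-s\partial_{-j}\Big),\quad
\bar a_j=-is\partial_{-j},\quad\bar a_{-j}=i\Big(\frac{j\phi_{-j}}s-s\partial_j\Big).
\]
These are two commuting families as in (E3). By induction on the polynomial degree, they identify $\mathcal V$ with the tensor product of two Fock modules, with vacuum $e^{iU}$. Let $L_m,\bar L_m$ be the associated Virasoro operators. For $j\geq1$ we have $j\phi_j=is(\bar a_j-a_{-j})$ and $j\phi_{-j}=is(a_j-\bar a_{-j})$. Therefore
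\begin{align*}
\mathcal W_m&=\sum_{j\geq1}(a_{-j}-\bar a_j)a_{j+m}+\sum_{j=1}^m(a_j-\bar a_{-j})a_{m-j}+\sum_{j>m}(a_j-\bar a_{-j})\bar a_{j-m}\\
&\quad-\frac12\sum_{j=1}^{m-1}(a_j-\bar a_{-j})(a_{m-j}-\bar a_{j-m})\ =\ L_m-\bar L_{-m}.
\end{align*}
The reflection $x\mapsto-x$ preserves $\Q$ and exchanges the two families. Hence the functional $\ell=\Q[\cdot]$ on $\mathcal V$ satisfies
\begin{equation}\label{ish}
\ell(\bar L_{-m}v)=\ell(L_mv),\qquad\ell(L_{-m}v)=\ell(\bar L_mv),\qquad m\geq1.
\end{equation}

Here $h=b/8\in(0,\frac14)$. By (E3), every vector of positive total level is a sum of vectors of the form $L_{-m}v$ and $\bar L_{-m}v$ of that level. The relations (\ref{ish}) lower the level, so they determine $\ell$ from the single number $\ell(e^{iU})$. The functional $e^{iU}P\mapsto P(0)$ also satisfies (\ref{ish}), since every term of $\mathcal W_m$ begins with a factor $\phi_j$. Consequently,
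\[
\Q[e^{iU}P]=\Q[\cos U]\,P(0)\qquad\mbox{for every polynomial }P.
\]
By the Gaussian tails, these moments identify the image of the complex measure $e^{iU}d\Q$ under $\phi-U$ as $\Q[\cos U]\,\delta_0$. It follows from (\ref{lower}) that $\Q(\phi-U=0)\geq c$.\qed

\section{Proof of the reconstruction part in Theorem \ref{main}}

Throughout this section, $\beta<1/\sqrt2$. We first work on the whole circle, with an independent uniform phase $U$:
\[
\theta=U+\beta X,\qquad\theta_\e=U+\beta X_\e,\qquad\mu=e^{iU}\mu_X.
\]
The first proposition supplies the small-scale polynomial functionals. The second reconstructs the field on the circle, and the third reconstructs it on a half-circle.

\begin{prop}\label{est}
Fix $m\geq1$ and $\delta>0$, and let $\e$ be small. For any $l\leq m$, any points $x_1,\ldots,x_l\in\T$, possibly repeated, and any signs $q_j=\pm1$, there is a function $T$ of the restriction of $\mu$ to the $\e$-neighborhood of these points such that
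\[
|T|\leq\e^{-\delta},\qquad\E\Big|\E[T|\theta_\e]-e^{i\sum_jq_j\theta_\e(x_j)}\Big|\leq C\e^2.
\]
The constant $C$ does not depend on $\e$ or on the points.
\end{prop}
{\it Proof}. Put $\nu^{1}=e^{-\beta^2C_\e(0)/2}\mu=e^{i\theta_\e}\mu_{X^\e}$, and let $\nu^{-1}$ be its complex conjugate. Let $\eta=\e^{1+\delta/m^2}$, and fix an integer $M\geq2m^2/\delta$. Choose successively arcs $I_j$ of length $\eta$, at mutual distances at least $\eta$, with $I_j\subset[x_j,x_j+5m\eta]$. Choose $\psi_j\in C_c^\infty(I_j)$ with $|\psi_j|\leq C/\eta$ and $\int\psi_jp=p(x_j)$ for all polynomials $p$ of degree less than $M$. These choices can be made measurably in the points. Define
\[
T_0=\int\Upsilon(u)\prod_{j=1}^l\psi_j(u_j)\nu^{q_j}(du_j),\qquad
\Upsilon(u)=\exp\Big(\beta^2\sum_{i<j}q_iq_jK_\e(u_i-u_j)\Big).
\]
The factor $\Upsilon$ cancels the correlation function of $\mu_{X^\e}$ exactly. Hence $\E[T_0|\theta_\e]=\prod_j\int\psi_je^{iq_j\theta_\e}$. By Taylor's formula, this differs from the target by $O((\eta/\e)^M)=O(\e^2)$ in $L^1(\Omega)$.

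We now bound the moments of $T_0$. We have
\[
\nu^1=e^{\beta^2(C_\eta(0)-C_\e(0))/2}\,e^{i\theta_\eta}\mu_{X^\eta},
\]
and the law of $X^\eta(\eta\,\cdot)$ on $[0,1]$ does not depend on $\eta$. Conditioning on $\theta_\eta$ and applying (E1), we get $\|\nu^{\pm1}(\psi)\|_{L^p(\Omega)}\leq C_p\,\eta(\e/\eta)^{1/2}\|\psi\|_\infty$ for $\psi$ supported in an arc of length $\eta$.

On the product of the arcs $I_j$, each enlarged by $\eta/4$, the derivatives of $\Upsilon$ of order $r$ are $O((\e/\eta)^{m(m-1)/2}\eta^{-r})$. After a smooth cutoff, $\Upsilon$ therefore has a Fourier series on this box whose coefficients have absolute sum $O((\e/\eta)^{m(m-1)/2})$. H\"older's inequality gives
\[
\|T_0\|_{L^p(\Omega)}\leq C_p(\e/\eta)^{m^2/2}=C_p\,\e^{-\delta/2}.
\]
Take $T=T_0\1_{\{|T_0|\leq\e^{-\delta}\}}$. Choosing $p$ large, we obtain $\E|T-T_0|\leq C\e^2$.\qed

\begin{prop}\label{global}
The field $X$ is measurable with respect to the chaos $\mu$ on $\T$.
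\end{prop}
{\it Proof}. Choose $\delta>0$ with $\alpha:=1-6\delta>2\beta^2$. Let $(z,\e)$ run along the sequence given by Proposition \ref{SG} for $b=4\beta^2$, and let $c>0$ be the mass of the limiting atom. Set
\[
a=\e^{2\delta},\qquad w(y)=1+a\cos y,\qquad\Lambda=2z/a^2.
\]
For small $\e$, we have $\Lambda\leq\e^{-1+\delta}$.

\medskip
\underline{An auxiliary experiment}. Let $\theta^*$ be independent of everything above, with the law of $\theta_\e$ weighted by $\exp(z\int\cos2\theta^*)$. Put $A=\theta_\e+\theta^*$ and $B=\theta_\e-\theta^*$, modulo $2\pi$. Then $A-B$ has law $\langle\cdot\rangle_{z,\e}$. Given $(A,B)$, let $\Pi=\{(x_j,y_j)\}$ be a Poisson process on $\T^2$ with intensity
\[
\Lambda\,w(y-A(x))\,w(y-B(x))\,dx\,\frac{dy}{2\pi}.
\]
Its total mass is $2\pi\Lambda+z\int\cos2\theta^*$. So the exponential factor in the Poisson likelihood cancels the weight of $\theta^*$. Without that weight, $A$ and $B$ are independent and identically distributed. The remaining likelihood is
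\[
\prod_jw(y_j-A(x_j))\prod_jw(y_j-B(x_j)).
\]
We conclude that \emph{$A$ and $B$ are independent and identically distributed given $\Pi$}.

\medskip
\underline{Simulation from the chaos}. We construct a process $\widetilde\Pi$ from $\mu$ and independent randomness, such that
\begin{equation}\label{TV}
d_{TV}\big((\theta_\e,\Pi),(\theta_\e,\widetilde\Pi)\big)\to0.
\end{equation}
The pair $(\theta^*,\{x_j\})$ is independent of $\theta_\e$, so it can be sampled directly. Given $\theta^*$, the positions form a Poisson process with intensity at most $2\Lambda$. Form groups by joining positions at distance at most $4\e$, and fix an integer $m_0>1/\delta$. The probability that some group has more than $m_0$ points is $O(\Lambda(\Lambda\e)^{m_0})=o(1)$. The probability that there are more than $1/\e$ points is also $o(1)$. We may disregard both events.

Given $\theta_\e$, $\theta^*$ and the positions, the marks $y_j$ are independent. With $t=y-\theta_\e(x_j)$, the density of $y_j$ with respect to $dy/2\pi$ is
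\[
1+\frac{2a\cos\theta^*(x_j)\cos t+\frac{a^2}2\cos2t}{1+\frac{a^2}2\cos2\theta^*(x_j)}.
\]
The joint density of the marks in a group of $l\leq m_0$ points therefore has the form
\begin{equation}\label{density}
1+{\rm Re}\sum_{q\in\{-2,\ldots,2\}^l\setminus\{0\}}c_q\,e^{-iq\cdot y}\,e^{i\sum_jq_j\theta_\e(x_j)},
\end{equation}
where $|c_q|\leq2a$ and $c_q$ depends only on $\theta^*$ and the positions.

Replace each last exponential by the variable $T$ of Proposition \ref{est}, with $m=2m_0$. Since $a\e^{-\delta}\to0$, the result is still a probability density. Use it to draw the marks of $\widetilde\Pi$, independently for different groups.

Given $\theta_\e$, $\theta^*$ and the positions, different groups use independent restrictions of $X^\e$. Their marks are thus independent, with densities obtained from (\ref{density}) by substituting $\E[T|\theta_\e]$. The expected total variation error is $O(\e^2)$ per group, and there are at most $1/\e$ groups. This proves (\ref{TV}).

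\medskip
\underline{The conditional law of $X$ has atoms}. Let $\|\cdot\|$ be the $H^{-1}$ norm modulo constants, and fix $\eta>0$. By Proposition \ref{SG}, $\liminf\Prob(\|A-B\|<\eta)\geq c$. Let $A'$ be a third independent sample from the conditional law given $\Pi$. By Jensen's inequality, both $B$ and $A'$ lie within $\eta$ of $A$ with probability at least $c^2-o(1)$. On this event $\|A'-\beta X_\e\|<2\eta$, because $\beta X_\e=(A+B)/2$ modulo constants.

Apply the same sampling rule to $\widetilde\Pi$. By (\ref{TV}), for small $\e$ this produces a function $\widetilde A$ of $\mu$ and independent randomness with $\Prob(\|\widetilde A-\beta X\|<3\eta)\geq c^2/2$. Let $X'$ be a conditionally independent copy of $X$ given $\mu$. A second use of Jensen's inequality gives $\Prob(\beta\|X-X'\|<6\eta)\geq c^4/4$. Letting $\eta\to0$, we find that
\[
p:=\Prob(X'=X\,|\,\theta)\qquad\mbox{satisfies}\qquad\E[p]\geq c^4/4.
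\]
Note that $p$ is the mass that the conditional law of $X$ given $\mu$ assigns to the true value.

\medskip
\underline{A zero-one law}. Adding a constant to $\theta$, or composing $\theta$ with a M\"obius map, preserves its law modulo $2\pi$. By (C2), these operations preserve $\sigma(\mu)$, and they clearly preserve $\sigma(X)$. So $p$ is a M\"obius invariant function of $X$.

The iterates of a hyperbolic M\"obius map $\mathsf m$ act on $X$ in a mixing way. Indeed, for smooth $f,g$, the Cameron--Martin inner product of $f\circ\mathsf m^n$ and $g$ is a multiple of $\int(f\circ\mathsf m^n)(-\Delta)^{1/2}g$. This tends to zero, since $f\circ\mathsf m^n$ converges boundedly to a constant almost everywhere. Hence $p$ is a positive constant.

Let $h$ be a real, mean-zero trigonometric polynomial, and let $R_h$ be the Cameron--Martin density of $X+h$. This shift multiplies $\mu$ by $e^{i\beta h}$, so it preserves $\sigma(\mu)$ and $\sigma(X)$. Under $R_h\,d\Prob$, the conditional mass of the true value is therefore again $p$. By Bayes' formula it is also $pR_h/\E[R_h|\mu]$. Thus $R_h$ is $\sigma(\mu)$-measurable for every $h$, and so is every Fourier coefficient of $X$.\qed

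To localize this result we need a uniqueness lemma.

\begin{lemma}\label{sob}
Let $\Gamma,\widetilde\Gamma$ be fields (\ref{cov}) on $(0,\infty)$ with the same law, whose covariance is $-\log|x-y|$ on mean-zero test functions. Suppose they are coupled so that $D=\widetilde\Gamma-\Gamma\in H^{1/2}_{\rm loc}$ and $\mu_{\widetilde\Gamma}=\zeta\mu_\Gamma$, for a random constant $\zeta$ with $|\zeta|=1$. Then $D$ is almost surely constant.
\end{lemma}
{\it Proof}. For $s<1/2$, $e^{i\beta D*\rho_\eta}$ converges to $e^{i\beta D}$ in $H^s_{\rm loc}$. By (C1), $\mu_{\widetilde\Gamma}=e^{i\beta D}\mu_\Gamma$. Hence $G\mu_\Gamma=0$, where $G=e^{i\beta D}-\zeta\in H^{1/2}_{\rm loc}$.

Fix $x>0$, and let $G_r$ be the mean of $G$ on $(x-r,x+r)$. The seminorm
\[
[G]_E^2=\iint_{E\times E}\frac{|G(u)-G(v)|^2}{(u-v)^2}\,dudv
\]
is scale invariant and tends to zero on shrinking intervals $E$. So $G(x+r\cdot)-G_r\to0$ in $H^{1/2}(-1,1)$. Up to a phase, a deterministic normalization $\mu_r$ of $\mu_\Gamma(x+r\cdot)$ has a law on $(-1,1)$ that does not depend on $r$. It follows that $G_r\mu_r(\psi)\to0$ in probability for every $\psi\in C_c^\infty(-1,1)$. Since $\mu_r\neq0$ almost surely, $G_r\to0$ in probability.

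By Lebesgue differentiation and Fubini's theorem, $G=0$ almost everywhere. So $D$ takes its values in a coset of $(2\pi/\beta)\mathbb Z$. An $H^{1/2}_{\rm loc}$ function with this property is constant, see \cite{BN}.\qed

\begin{prop}\label{local}
Modulo constants, $X|_{(0,\pi)}$ is measurable with respect to $\mu_X|_{(0,\pi)}$.
\end{prop}
{\it Proof}. \underline{Separation of the two half-circles}. Parametrize them by $x=\pm2\arctan e^u$, $u\in\R$. On mean-zero test functions, the covariance of $X$ becomes $-\log|\sinh\frac{u-v}2|$ within one half, and $-\log\cosh\frac{u-v}2$ between the halves. Modulo a common constant, the two restrictions of $X$ can therefore be represented as
\[
\Xi=Z+S\qquad\mbox{and}\qquad Z'+S.
\]
Here $Z,Z',S$ are independent. The fields $Z,Z'$ are stationary, with covariance $\log\coth(|u|/2)$. The process $S$ is smooth, and its derivative is stationary with spectral density $\pi\omega/\sinh\pi\omega$. We realize this derivative by applying the Fourier multiplier $(\pi\omega/\sinh\pi\omega)^{1/2}$ to a white noise $W$. Modulo constants, $\Xi$ is stationary, with spectral density $\pi\coth(\pi\omega)/\omega$.

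By Proposition \ref{global} and (C1)--(C3), $Z$ modulo constants is a function of $(\mu_Z,Z',S,U)$. Discarding independent information, it is a function of $\mu_Z$.

Let $\G$ be the $\sigma$-field generated by $\mu_\Xi\otimes\overline{\mu_\Xi}$. It records $\mu_\Xi$ up to a global phase, and is translation invariant. From $\G$ and $W$ we recover $\mu_Z\otimes\overline{\mu_Z}$. We then recover $\mu_Z$, because its averages over $[-n,n]$ tend to $1$ in $L^2(\Omega)$. Thus
\begin{equation}\label{withW}
\Xi\mbox{ modulo constants is measurable with respect to }\G\vee\sigma(W).
\end{equation}
It remains to remove $W$. From now on, $\Xi$ is considered modulo constants.

\medskip
\underline{The information rate of $W$ is finite}. Let $\mathcal O_n$ be the $\sigma$-field generated by $W$ on $[-n,n]$. Comparing spectral densities, the variance of $\E[W(h)|\Xi]$ is $(h,Rh)_{L^2}$, where $R$ is the Fourier multiplier $1/\cosh\pi\omega$.

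In a finite-dimensional subspace of $L^2[-n,n]$, take an orthonormal basis $(e_i)$ diagonalizing this form. The mutual information between $(W(e_i))_i$ and $\Xi$ is $-\frac12\sum_i\log(1-(e_i,Re_i))$. Jensen's inequality and Bessel's inequality $\sum_i|\hat e_i(\omega)|^2\leq2n$ then give
\begin{equation}\label{info}
\mathcal I(\mathcal O_n;\Xi)\leq-\frac n{2\pi}\int_\R\log\Big(1-\frac1{\cosh\pi\omega}\Big)d\omega=Cn,\qquad C<\infty.
\end{equation}

\medskip
\underline{Replacing $W$ by Gaussian side information}. Let $\mathcal H$ be the Cameron--Martin space of $\Xi$, and let $(\Xi_i)$ be the coordinates of $\Xi$ in an orthonormal basis. Put $Y_r=(r\Xi_i+B_r^i)_i$, with independent Brownian motions $B^i$. As a field, $Y_r=r\Xi+\sqrt r\,\Xi''$, where $\Xi''$ is an independent copy of $\Xi$. Set
\[
\G_r=\G\vee\sigma(Y_r),\qquad\Delta_{r,n}=\E[\Xi|\G_r\vee\mathcal O_n]-\E[\Xi|\G_r].
\]
Apply (E4) to the first $N$ coordinates, once given $\G$ and once given $\G\vee\mathcal O_n$. The difference of the two informations is the conditional information $\mathcal I(\mathcal O_n;(Y_1^i)_{i\leq N}|\G)$. By data processing, it is at most $\mathcal I(\mathcal O_n;\Xi)$. Let $N\to\infty$. Martingale convergence, Fatou's lemma and (\ref{info}) give
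\[
\int_0^1\E\|\Delta_{r,n}\|_{\mathcal H}^2\,dr\leq2Cn.
\]

The squared norm of $\mathcal H$ is comparable to $\int\min(\omega^2,|\omega|)|\hat h(\omega)|^2d\omega$. Hence $\sum_{j\in\mathbb Z}[h]^2_{(j-1,j+1)}\leq C\|h\|^2_{\mathcal H}$. For each $n$ there is thus an integer $|j_n|\leq n/2$ such that $\int_0^1\E[\Delta_{r,n}]^2_{(j_n-1,j_n+1)}dr$ is bounded independently of $n$.

Translate by $-j_n$. The window on which $W$ is observed still contains $[-n/2,n/2]$. By (\ref{withW}), the translated fields converge to $\Delta_r=\Xi-\E[\Xi|\G_r]$ in $L^2(\Omega)$, against every mean-zero test function. Lower semicontinuity gives
\[
\int_0^1\E\big([\Delta_r]^2_{(-1,1)}\big)\,dr<\infty.
\]
By stationarity, for almost every $r\in(0,1)$ we have $\Delta_r\in H^{1/2}_{\rm loc}$ almost surely.

For such $r$, take two conditionally independent copies of $\Xi$ given $\G_r$. They differ by an $H^{1/2}_{\rm loc}$ function, and they have the same chaos up to a phase. Lemma \ref{sob}, in the variable $x=e^u$, shows that they coincide. So $\Xi$ is $\G_r$-measurable. This extends to every $r>0$, since $Y_{r'}$ can be simulated from $Y_r$ when $r'<r$.

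\medskip
\underline{Removing the side information}. Write
\[
\Xi=\frac{Y_r}{1+r}+\frac{\Xi'}{\sqrt{1+r}},
\]
where $\Xi'$ has the law of $\Xi$ and is independent of $Y_r$. By (C3), $\G_r$ is contained in the $\sigma$-field generated by $Y_r$ and the chaos of $\Xi'$ with parameter $\beta'=\beta/\sqrt{1+r}$. So $\Xi'$ is a function of these two objects. By independence, it is a function of its chaos alone. Every $\beta'\in(0,1/\sqrt2)$ arises from some $\beta<1/\sqrt2$ and $r>0$, which completes the proof.\qed

In view of Section \ref{sec:red}, Proposition \ref{local} proves the first part of Theorem \ref{main}.

\section{Proof of the non-reconstruction part in Theorem \ref{main}}

Assume that $1/\sqrt2<\beta<1$, and recall that $J=(0,\pi)$.

\medskip
\underline{Jumps at random locations}. For $x\in\T$, consider the sawtooth function
\[
s_x(y)=\sum_{n\geq1}\frac{\sin n(y-x)}n,
\]
which equals $(\pi-y+x)/2$ for $0<y-x<2\pi$. The first $N$ pairs of coefficients of $X+\gamma s_x$ have the following density with respect to those of $X$:
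\[
\exp\Big(\gamma\sum_{n\leq N}\frac{N_n'\cos nx-N_n\sin nx}{\sqrt n}-\frac{\gamma^2}2\sum_{n\leq N}\frac1n\Big).
\]
The first sum is a partial sum of the conjugate field of $X$, which has the same law as $X$. Now take $x$ uniform and independent of $X$. By (E2), the law of $X+\gamma s_x$ is equivalent to that of $X$ whenever $|\gamma|<\sqrt2$.

Let $x,y$ be independent uniform points, independent of $X$, and let $E$ be the positively oriented arc from $x$ to $y$. Since $1/\beta<\sqrt2$, two applications of the preceding statement show that both fields $X\pm\beta^{-1}(s_x-s_y)$ have laws equivalent to that of $X$.

We have $s_x-s_y=\pi\1_E-|E|/2$. Constants belong to the Cameron--Martin space of $X|_J$, so, conditioning on $(x,y)$, we may drop the term $|E|/2$ on $J$. Consequently, each of the fields
\[
X_\pm=\Big(X\pm\frac\pi\beta\1_E\Big)\Big|_J
\]
has a law equivalent to that of $X|_J$.

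\medskip
\underline{The two fields have the same chaos}. The functions $\eta^{-\beta^2/2}e^{i\beta X_\pm*\rho_\eta}$ coincide outside neighborhoods of $x$ and $y$ of length $O(\eta)$. Their integrals against a test function therefore differ by $O(\eta^{1-\beta^2/2})$, and the two limits agree.

Suppose that $X(f')$ is $\mathcal F_J$-measurable for some $f\in C_c^\infty(J)$. It is then almost surely a Borel function of the limit in (C2). By equivalence of the laws, the same formula holds for $X_+$ and for $X_-$. Hence, almost surely,
\[
0=X_+(f')-X_-(f')=\frac{2\pi}\beta\big(f(y)-f(x)\big).
\]
So $f$ is constant on $\T$, and therefore zero. This proves the second part of Theorem \ref{main}.\qed

\end{document}
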